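# Exact dimension formulas for badly approximable vectors: Cantor sets, self-similar sets, and curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Variants of Schmidt's game give lower bounds for the dimension of the set $\mathrm{BA}_d(\epsilon)$ of $\epsilon$-badly approximable vectors on a fractal $J\subset\mathbb R^d$. We show that for all sufficiently small $\epsilon$ this dimension is exactly $\dim_H\mathrm{BA}_d(\epsilon)+\dim_HJ-d$ when $J$ is

- the ternary Cantor set, which answers a question of Broderick, Fishman and Simmons for small $\epsilon$;
- any self-similar set with the open set condition that is not contained in a hyperplane;
- any smooth planar arc with nonvanishing curvature.

We also show that a random point of $J$ and a random point of the unit cube are almost equally likely to be $\epsilon$-badly approximable up to height $Q$, with a relative error that is uniform in $Q$.

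## 1. Introduction

Fix a norm $|\cdot|$ on $\mathbb R^d$, and let
$$\mathrm{BA}_d(\epsilon,Q)=\{s\in\mathbb R^d:\ |s-p/q|>\epsilon q^{-\frac{d+1}d}\ \text{ for all }p\in\mathbb Z^d,\ 1\le q\le Q\},\qquad \mathrm{BA}_d(\epsilon)=\bigcap_Q\mathrm{BA}_d(\epsilon,Q).$$
This paper is concerned with three questions about these sets. The first was raised for the ternary Cantor set $C$ by Broderick, Fishman and Simmons [6].

**Question 1.1.** Badly approximable vectors have full dimension in $C$ and in many other fractals $J$ [8, 13, 15]. How much dimension is lost when the constant $\epsilon$ is prescribed? That is, what is $\dim_H(\mathrm{BA}_d(\epsilon)\cap J)$?

**Question 1.2.** By the solution of Davenport's problem [2, 5], badly approximable vectors also have full dimension in curves such as the parabola. How much dimension is lost there?

**Question 1.3.** How likely is a random point of $J$ to lie in $\mathrm{BA}_d(\epsilon,Q)$, when $\epsilon$ is fixed and $Q\to\infty$?

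The game-theoretic bounds of [6] use only the regularity of $J$, and this does not determine the answers: a very regular fractal can be contained in $\mathrm{BA}_d(\epsilon)$. We use instead the effective equidistribution, in the space of lattices, of expanding translates of $J$. It was proved for self-similar measures by Bénard, He and Zhang [3, 4], and for planar curves by Yang [22].

By Dani's correspondence [7], all three questions concern orbits that avoid a neighborhood of the cusp for a long time $T$. Equidistribution controls one time at a time, with an absolute error. We need to control $T$ simultaneous conditions, with an error that is small relative to an exponentially small probability.

To do this, we follow the orbit of a random point of $J$ up to time $j$, and then let it make a small random jump. For small $j$, the resulting survival probability hardly depends on $J$. For $j=T$, it is the probability we want. We bound the effect of moving the jump from time $j$ to time $j+1$ by an $L^2$ estimate, which gains an exponential factor whose rate is independent of $\epsilon$. The conditions imposed before time $j$ are simply discarded, which loses an exponential factor whose rate tends to zero with $\epsilon$. For small $\epsilon$ the errors are therefore summable.

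## 2. Main results

The guiding heuristic of [6] is that codimensions add when two unrelated fractals are intersected. For $\delta=\dim_HJ$, it predicts
$$\dim_H(\mathrm{BA}_d(\epsilon)\cap J)=\dim_H\mathrm{BA}_d(\epsilon)+\delta-d.\tag{2.1}$$
Formulas of this kind are classical when one of the sets is moved at random [16]. For sets in a prescribed position, the theorems of Shmerkin [18] and Wu [21] on Furstenberg's conjecture give an upper bound, in the case of $\times2$- and $\times3$-invariant sets. We prove that (2.1) holds with equality.

All iterated function systems below consist of finitely many contracting Euclidean similarities, unless stated otherwise.

**Theorem 2.1.** *Let $J\subset\mathbb R^d$ be a self-similar set that satisfies the open set condition and is not contained in an affine hyperplane. Then (2.1) holds for all sufficiently small $\epsilon>0$. The box dimension of $\mathrm{BA}_d(\epsilon)\cap J$ exists and has the same value.*

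Simmons [19] proved that $d-\dim_H\mathrm{BA}_d(\epsilon)\sim k_d\epsilon^d$ as $\epsilon\to0$, where
$$k_d=\frac{d\cdot\operatorname{vol}\{s:|s|\le1\}}{(d+1)\zeta(d+1)}.$$
Let $F_n$ be the set of irrationals in $(0,1)$ with all partial quotients at most $n$. Hensley [10] proved that $\dim_HF_n=1-\frac6{\pi^2n}-\frac{72\log n}{\pi^4n^2}+O(n^{-2})$. Since $(0,1)\cap\mathrm{BA}_1(\frac1{n+1})\subset F_n\subset\mathrm{BA}_1(\frac1{n+2})$ for all $n$, we obtain the following.

**Corollary 2.2.** *For $J$ as in Theorem 2.1,*
$$\dim_H(\mathrm{BA}_d(\epsilon)\cap J)=\delta-k_d\epsilon^d+o(\epsilon^d).$$
*For the ternary Cantor set,*
$$\dim_H(F_n\cap C)=\frac{\log2}{\log3}-\frac6{\pi^2n}-\frac{72\log n}{\pi^4n^2}+O(n^{-2}).$$

For comparison, [6] gives $\dim_H(\mathrm{BA}_1(\epsilon)\cap C)\ge\delta-O(\epsilon^\delta)$. To our knowledge, even the order of magnitude of the loss was unknown. Koivusalo and Ward [14] have recently used porosity to study $\mathrm{BA}_d(\epsilon)$ and its intersections with manifolds. For the parallel problem about well approximable points on fractals, see He and Liao [9].

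Question 1.2 has the same answer.

**Theorem 2.3.** *Let $J\subset\mathbb R^2$ be a compact $C^\infty$ arc with nowhere vanishing curvature. Then for all sufficiently small $\epsilon>0$, the Hausdorff and box dimensions of $\mathrm{BA}_2(\epsilon)\cap J$ equal $\dim_H\mathrm{BA}_2(\epsilon)-1$.*

The proof gives (2.1) for any submanifold of $\mathbb R^d$ that satisfies conditions (M1) and (M2) of §6.2.

Both theorems rest on an estimate which also answers Question 1.3. It requires no separation condition.

**Theorem 2.4.** *Let $\mu$ be a self-similar probability measure on $\mathbb R^d$ that is not supported in an affine hyperplane, or normalized arc length on a curve as in Theorem 2.3. There is $c>0$ such that for all sufficiently small $\epsilon>0$ and all $Q\ge1$,*
$$\mu\big(\mathrm{BA}_d(\epsilon,Q)\big)=\big(1+O(\epsilon^c)\big)\operatorname{Leb}\big(\mathrm{BA}_d(\epsilon,Q)\cap[0,1]^d\big).$$
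*The implied constant is independent of $\epsilon$ and $Q$.*

**Remark.** The threshold for $\epsilon$ depends on the rate of equidistribution, and we do not compute it. In particular, we do not decide whether $F_2\cap C\neq\emptyset$, as predicted in [6].

**Remark.** Several ingredients of the proof have precedents.

- The passage from self-similar measures to random walks on the space of lattices is due to Simmons and Weiss [20].
- Algom, Rodriguez Hertz and Wang [1] renormalize a Littlewood–Paley piece and use effective equidistribution to reduce its estimation to an averaged bound. They obtain absolute continuity of projections, which concerns almost every slice, whereas we need one prescribed intersection.
- Lemma 3.4 uses the principle that repeated convolution of measures on generating submanifolds of a Lie group is smoothing, as in Ricci and Stein [17].

**Conventions.** We write $A\lesssim B$ or $A=O(B)$ if $|A|\le KB$ for a constant $K$. Constants may depend on $d$, the norm, and the measure under study. They are independent of $\epsilon$ unless we write $\lesssim_\epsilon$. We always assume that $\epsilon$ is small in terms of these constants.

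## 3. Survivor sets and their properties

Let $G=\mathrm{SL}_{d+1}(\mathbb R)$, and let $X=G/\mathrm{SL}_{d+1}(\mathbb Z)$ be the space of unimodular lattices, with invariant probability measure $m$. Put $x_0=\mathbb Z^{d+1}$ and
$$a_t=\begin{pmatrix}e^{\frac t{d+1}}I&0\\0&e^{-\frac{dt}{d+1}}\end{pmatrix},\qquad u_s=\begin{pmatrix}I&s\\0&1\end{pmatrix},\qquad v_w=\begin{pmatrix}I&0\\w^{\mathsf T}&1\end{pmatrix}.$$
Then $a_tu_sa_{-t}=u_{e^ts}$ and $a_tv_wa_{-t}=v_{e^{-t}w}$.

Fix a right-invariant Riemannian metric on $G$, give $X$ the quotient metric, and let $B_\rho\subset G$ be the ball of radius $\rho$ about the identity. For a real function $F$, we write $\|F\|$ for the sum of its supremum norm and its Lipschitz constant. The symbols $\|\cdot\|_p$ and $\langle\cdot,\cdot\rangle$ refer to $L^p(m)$.

For $y\in X$, let $\operatorname{sys}(y)$ be the minimum of $\max(|p|,|q|)$ over the nonzero $(p,q)\in y\subset\mathbb R^d\times\mathbb R$. Put
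$$r=\epsilon^{\frac d{d+1}},\qquad\psi(y)=\min_{0\le t\le1}\log\frac{\operatorname{sys}(a_ty)}r.$$
The Lipschitz constant of $\psi$ is $O(1)$. Moreover, $re^{\psi(y)}$ is the minimum over $y\setminus\{0\}$ of a fixed homogeneous function comparable to a norm. So Siegel's mean value formula gives, for bounded $t$ and $\zeta>0$,
$$m\{\psi\le t\}\lesssim\epsilon^d,\qquad m\{|\psi-t|\le\zeta\}\lesssim\zeta.\tag{3.1}$$

**Definition 3.1.** Fix $b\in\{0,1\}$. For an integer $T\ge0$, let $f_T$ be the indicator function of the *survivor set*
$$\{y\in X:\ \psi(a_jy)>-be^{j-T}\ \text{ for }j=0,\dots,T-1\}.$$
Let $P_T=m(f_T)$. For a function $\Phi$ on $X$, let $f_T^\Phi=f_T\cdot(\Phi\circ a_T)$.

Sections 3 and 4 apply to both values of $b$. Note that $f_T(y)\le f_{T-j}(a_jy)$ for $0\le j\le T$.

The case $b=0$ describes $\mathrm{BA}_d(\epsilon,Q)$. Indeed, for $q\ge1$, the vector $a_tu_s(-p,q)$ has size at most $r$ for some $t\in[0,T]$ exactly when $q\le re^{dT/(d+1)}$ and $|qs-p|\le\epsilon q^{-1/d}$. Nonzero integer vectors with $q=0$ never become this short. Thus
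$$f_T(u_sx_0)=1\iff s\in\mathrm{BA}_d\big(\epsilon,re^{\frac{dT}{d+1}}\big)\qquad(b=0),\tag{3.2}$$
and $s\in\mathrm{BA}_d(\epsilon)$ if and only if $\psi(a_ju_sx_0)>0$ for all $j\ge0$.

The case $b=1$ is suited to covering arguments. Since $\psi$ is Lipschitz, there is $c_1>0$ such that
$$f_S(y)=1,\quad S>T,\quad|s|\le c_1e^{-T}\quad\Longrightarrow\quad f_T(u_sy)=1\qquad(b=1).\tag{3.3}$$

### 3.1. Regularity of the survivor sets

Put $j_0=\lceil\log^2(1/\epsilon)\rceil$ and $\alpha=1/j_0$. Thus $\alpha$ tends to zero with $\epsilon$, but is much larger than $\epsilon^d$. We will measure errors against
$$M_T=\max_{0\le k\le T}e^{-\alpha k}M^0_{T-k},\qquad\text{where}\qquad M_T^0=\sup_{x\in X}\int_{[0,1]^d}f_T(u_sx)\,ds.$$
We have $P_T\le M_T$, $M_T\ge e^{-\alpha T}$, and $M_{T-k}\le e^{\alpha k}M_T$. Later we will prove that $M_T\le2P_T$.

For $0<\rho\le1$, a *$\rho$-kernel* is a probability density $\theta$ on $G$ that is supported in $B_{O(\rho)}$, is bounded by $O(\rho^{-\dim G})$, and has Lipschitz constant $O(\rho^{-\dim G-1})$. We write $\theta F(y)=\int F(gy)\theta(g)\,dg$.

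**Lemma 3.2.** *Let $f=f_T^\Phi$, where $\Phi\ge0$ and $\|\Phi\|\le1$.*

1. *For every $\rho$-kernel $\theta$, we have $\sup\theta f\lesssim\rho^{-\alpha}M_T$ and $\|\theta f\|\lesssim\rho^{-1-\alpha}M_T$.*
2. *For $|w|\le1$, we have $\|f\circ v_w-f\|_1\lesssim|w|^{1/2}M_T$.*
3. *We have $0\le P_T-P_{T+1}\lesssim\epsilon^dM_T$.*

*Proof.* We first show that for all $y\in X$,
$$\rho^{-\dim G}\int_{B_{O(\rho)}}f_T(gy)\,dg\lesssim\rho^{-\alpha}M_T.\tag{3.4}$$
By covering the ball with boundedly many right translates of a smaller one, we may assume that its radius is small. Write $g=u_sh$, where $|s|\lesssim\rho$ and $h$ is block lower triangular. Haar measure is comparable to a product measure in these coordinates. So it suffices to bound, uniformly in $y'$, the average of $f_T(u_sy')$ over $s\in e^{-k}[0,1]^d$, where $k=\lceil\log(1/\rho)\rceil$.

If $k\le T$, then $f_T(u_sy')\le f_{T-k}(u_{e^ks}a_ky')$, and the average is at most $M^0_{T-k}\le e^{\alpha k}M_T$. If $k>T$, it is at most $1\le e^{\alpha k}M_T$. This proves (3.4). Part (1) follows, since $\theta f(hy)=\int f(gy)\theta(gh^{-1})\,dg$.

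For a Borel set $\Sigma\subset X$, average the inequality $\int_\Sigma f_T\,dm\le\int_{B_\rho\Sigma}f_T(gy)\,dm(y)$ over $g\in B_\rho$. By (3.4),
$$\int_\Sigma f_T\,dm\lesssim m(B_\rho\Sigma)\,\rho^{-\alpha}M_T.\tag{3.5}$$
Taking $\Sigma=a_1\{\psi\le-be^{-T-1}\}$ and $\rho=1$, and using (3.1), gives (3).

For (2), invariance of $m$ shows that $\|f_T\circ v_w-f_T\|_1$ is twice the measure of the set where $f_T(y)=1$ and $f_T(v_wy)=0$. For each such $y$ there is $j<T$ with
$$|\psi(a_jy)+be^{j-T}|\lesssim|w|e^{-j}\qquad\text{and}\qquad f_{T-j}(a_jy)=1.$$
By (3.1) and (3.5), the measure of this set is
$$\lesssim\sum_j(|w|e^{-j})^{1-\alpha}e^{\alpha j}M_T\lesssim|w|^{1/2}M_T.$$
Finally, $v_w$ changes $\Phi\circ a_T$ by $O(|w|)$, which contributes $O(|w|P_T)$. ∎

### 3.2. A smoothing estimate

**Definition 3.3.** Let $0<c\le1$. A probability measure $\nu$ on $\mathbb R^d$ is *$c$-decaying* if it is supported in the ball of radius $1/c$ about the origin, and the $\zeta$-neighborhood of every affine hyperplane has measure at most $\zeta^c/c$, for all $\zeta>0$.

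Define operators on $L^2(m)$ by
$$R_gF(y)=F(gy),\qquad A_\nu=\int R_{u_s}\,d\nu(s),\qquad V_\xi=\mathbb E\,R_{v_{\xi w}}.$$
Here $w$ is a random vector with a fixed smooth even density supported in the unit ball.

**Lemma 3.4.** *There is $\gamma_0=\gamma_0(c,d)>0$ such that for every $c$-decaying $\nu$, every $0<\xi\le1$ and every $g\in B_{\xi^5}$,*
$$\|A_\nu(R_g-I)V_\xi\|_{L^2\to L^2}\lesssim\xi^{\gamma_0}.$$

*Proof.* We may assume that $\xi$ is small. In this proof, norms of operators and matrices are operator norms. Let $S=A_\nu(R_g-I)V_\xi$ and
$$E_s=R_{u_s}(R_g-I)V_\xi^2(R_g^{-1}-I)R_{u_s}^{-1}.$$
By the Cauchy–Schwarz inequality, $SS^*\le\int E_s\,d\nu(s)$ as positive operators. So for $k=d+2$,
$$\|S\|^{2k}\le\int\|E_{s_1}\cdots E_{s_k}\|\,d\nu(s_1)\cdots d\nu(s_k).\tag{3.6}$$

Put $\hat s_i=(-s_i,1)$ and $\zeta=\xi^{1/5}$. Call $(s_1,\dots,s_k)$ *good* if any $d+1$ of the vectors $\hat s_i$ have determinant at least $\zeta$ in absolute value. Such a determinant is, up to sign, a product of $d$ distances, each from one of the points to the affine span of the preceding ones. Hence the tuples that are not good have measure $O(\zeta^{c/d})$. It therefore suffices to show that the integrand in (3.6) is $O(\xi)$ on good tuples.

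Fix a good tuple, and consider the linear map
$$\Lambda:\mathbb R^{dk}\to\mathfrak{sl}_{d+1},\qquad\Lambda(w_1,\dots,w_k)=\sum_iu_{-s_i}(v_{w_i}-I)u_{s_i}.$$
We claim that its adjoint with respect to the trace form satisfies
$$|\Lambda^*Y|\gtrsim\zeta^4\|Y\|\qquad(Y\in\mathfrak{sl}_{d+1}).\tag{3.7}$$
Let $\tau=|\Lambda^*Y|$. The trace of $Y$ times the $i$th summand is $(w_i,0)^{\mathsf T}u_{s_i}Y\hat s_i$. Hence $Y\hat s_i=\lambda_i\hat s_i+O(\tau)$ for some scalars $\lambda_i$. Write $\hat s_k=\sum_{i<k}t_i\hat s_i$. Cramer's rule gives $\zeta\lesssim|t_i|\lesssim\zeta^{-1}$, and so
$$\sum_{i<k}t_i(\lambda_i-\lambda_k)\hat s_i=O(\tau/\zeta).$$
The matrix with columns $\hat s_1,\dots,\hat s_{k-1}$ has inverse $O(1/\zeta)$. It follows that $\lambda_i-\lambda_k=O(\tau/\zeta^3)$, and then that $\|Y-\lambda_kI\|\lesssim\tau/\zeta^4$. Since $Y$ has trace zero, this proves (3.7).

Now expand all the differences in $E_{s_1}\cdots E_{s_k}$ except the first. We obtain boundedly many terms of the form
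$$\pm(R_{g'}-I)\int R_h\,d\pi(h)=\pm\int(R_{hg'}-R_h)\,d\pi(h),\qquad g'\in B_{O(\xi^5)}.$$
Here $\pi$ is the law of a product $\Xi(w_1,\dots,w_k)$ of the $k$ elements $u_{-s_i}v_{w_i}u_{s_i}$ and boundedly many fixed elements of $B_{O(\xi^5)}$. The vector $(w_1,\dots,w_k)$ has a smooth density, supported in a ball of radius $O(\xi)$, whose gradient has $L^1$ norm $O(\xi^{-1})$.

In exponential coordinates, $\Xi$ has bounded $C^2$ norm and $D\Xi=\Lambda+O(\xi)$ on this ball. By (3.7), the right inverse $D\Xi^{\mathsf T}(D\Xi\,D\Xi^{\mathsf T})^{-1}$ exists, is $O(\xi^{-1})$, and has derivative $O(\xi^{-4})$. Use it to lift a left-invariant unit vector field $Y$ to $\mathbb R^{dk}$, and integrate by parts. This gives
$$\Big|\int YF\,d\pi\Big|\lesssim\xi^{-4}\sup|F|\qquad(F\in C_c^\infty(G)).$$
So right translation by $g'$ changes $\pi$ by $O(\xi)$ in total variation, and each term has norm $O(\xi)$. ∎

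Combining the two lemmas gives the estimate on which the rest of the paper depends.

**Lemma 3.5.** *There is $\gamma=\gamma(c,d)\in(0,1/2)$ with the following property. Let $f$ be as in Lemma 3.2, let $0<\xi\le1$ and $\rho=\xi^{12}$, and let $\theta,\theta'$ be $\rho$-kernels. For $0\le\ell\le1+\log(1/\xi)$, put $H=(\theta'f-\theta f)\circ a_{-\ell}$. Then for every $c$-decaying $\nu$,*
$$\|H\|\lesssim\xi^{-14}M_T,\qquad|\langle H,A_\nu H\rangle|\lesssim\xi^{2\gamma}M_T^2.$$

*Proof.* Lemma 3.2(1) gives the first bound, and also $\|H\|_2\lesssim\rho^{-\alpha}M_T$. So we may assume that $\xi$ is small.

Let $\tilde f=\vartheta f$, where $\vartheta$ is a $\rho^2$-kernel. Then $\sup\tilde f\lesssim\rho^{-2\alpha}M_T$. Translation by an element of $B_{O(\rho^2)}$ changes $\theta$ and $\theta'$ by $O(\rho^{1-\dim G})$. So by (3.4),
$$(\theta'-\theta)f=(\theta'-\theta)\tilde f+O(\rho^{1-\alpha}M_T)$$
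uniformly on $X$.

For $|w|\le\xi$, conjugation by $v_w$ changes $\vartheta$ by $O(\xi)$ in $L^1(G)$. Together with Lemma 3.2(2), this gives $\|\tilde f-V_\xi\tilde f\|_1\lesssim\xi^{1/2}M_T$. Hence
$$\|\tilde f-V_\xi\tilde f\|_2\lesssim\xi^{1/4}\rho^{-\alpha}M_T.$$

It remains to treat
$$\big((\theta'-\theta)V_\xi\tilde f\big)\circ a_{-\ell}=\int(R_{a_\ell ga_{-\ell}}-I)\,V_{\xi e^{-\ell}}(\tilde f\circ a_{-\ell})\,(\theta'-\theta)(g)\,dg.$$
Here $a_\ell ga_{-\ell}\in B_{O(\xi^{11})}$ and $\xi^2/e\le\xi e^{-\ell}\le\xi$, so Lemma 3.4 applies. Altogether,
$$\|A_\nu H\|_2\lesssim(\rho+\xi^{1/4}+\xi^{\gamma_0})\rho^{-2\alpha}M_T.$$
As $\alpha$ is small, the lemma holds with $\gamma=\frac14\min(\gamma_0,\frac14)$. ∎

## 4. Admissible random vectors and their survival probabilities

We now isolate the property of a fractal or curve that we need.

**Definition 4.1.** Let $s$ be a random vector in $\mathbb R^d$, defined on a probability space with a filtration $(\mathcal F_n)_{n\ge0}$. Let $x\in X$, and write $y_t=a_tu_sx$. Given $0<c\le1\le D$, the pair $(s,x)$ is *$(c,D)$-admissible* if for every integer $n\ge0$ there are an $\mathcal F_n$-measurable vector $s_n$ and a $c$-decaying measure $\nu_n$ such that, for all bounded Lipschitz $F$:

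- **(A1)** $|s-s_n|\le c^{-1}e^{-n}$;
- **(A2)** $|\mathbb EF(y_n)-m(F)|\le De^{-cn}\|F\|$;
- **(A3)** $\mathbb E\big[\mathbb E(F(y_n)\mid\mathcal F_n)^2\big]\le\langle F,A_{\nu_n}F\rangle+De^{-cn}\|F\|^2$.

### 4.1. Self-similar measures are admissible

In this subsection $c'$ denotes a positive constant that may change from line to line. We use two known results. The first is the decay of matrix coefficients (see [11, §3]):
$$|\langle R_{u_w}F_1,F_2\rangle-m(F_1)m(F_2)|\lesssim(1+|w|)^{-c'}\|F_1\|\|F_2\|.\tag{4.1}$$
For the second, associate to a similarity $\phi(s)=e^{-t}Os+\phi(0)$, with $O\in\mathrm{SO}(d)$, the matrices $k_\phi=\operatorname{diag}(O,1)$ and $g_\phi=k_\phi^{-1}a_tu_{\phi(0)}$. Then
$$u_{\phi(s)}=a_{-t}k_\phi u_sg_\phi.\tag{4.2}$$

**Theorem 4.2** (Bénard–He–Zhang [4, Theorem 1.3]). *Consider a probability measure, not necessarily finitely supported, on the orientation-preserving similarities of $\mathbb R^d$. Suppose that it is contracting on average, has a finite exponential moment, and preserves no proper affine subspace. If $\phi$ is the composition of $N$ independent samples, then for all $x\in X$,*
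$$|\mathbb EF(g_\phi x)-m(F)|\lesssim\operatorname{sys}(x)^{-d-1}e^{-c'N}\|F\|.$$

Both results are stated in the sources for smooth functions. The Lipschitz versions follow by convolution, at the cost of decreasing the exponent. We have also used that the injectivity radius at $x$ is $\gtrsim\operatorname{sys}(x)^{d+1}$ [12].

**Proposition 4.3.** *Let $\mu$ be a self-similar measure not supported in an affine hyperplane, let $s$ have law $\mu$, and let $\lambda_0>0$. There is $c>0$ such that for all $\lambda\in[\lambda_0,1]$, $O\in\mathrm O(d)$ and $x\in X$, the pair $(\lambda Os,x)$ is $(c,D)$-admissible with $D\lesssim\operatorname{sys}(x)^{-d-1}$.*

*Proof.* Let $\sigma(\zeta)$ be the supremum of the $\mu$-measures of $\zeta$-neighborhoods of hyperplanes. By compactness, there is $n_0$ such that every hyperplane is at a definite distance from some cylinder of length $n_0$. Self-similarity then gives $\sigma(\zeta)\le(1-c')\sigma(K\zeta)$ for small $\zeta$. So $\sigma(\zeta)\lesssim\zeta^{c'}$.

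Generate $s$ by an infinite random word. For real $t\ge0$, let $\mathcal F_t$ be generated by the shortest prefix whose contraction ratio is at most $e^{-t}$. Then (A1) holds. Let $s'$ be a conditionally independent copy of $s$ given $\mathcal F_t$, and let $\nu_t$ be the law of $e^t(s'-s)$. This law is a mixture of bounded similar copies of $\mu$ with ratios comparable to $1$, so it is $c'$-decaying. We claim that for $\|F_1\|,\|F_2\|\le1$,
$$\mathbb E\big[F_1(a_tu_sx)F_2(a_tu_{s'}x)\big]=\langle F_1,A_{\nu_t}F_2\rangle+O\big(\operatorname{sys}(x)^{-d-1}e^{-c't}\big).\tag{4.3}$$

Cut the random word into successive blocks, each being the shortest nonempty word whose similarity preserves orientation. The blocks are independent and identically distributed, and their lengths have exponential tails. An affine subspace preserved by all blocks would support $\mu$. So Theorem 4.2 applies to the law of a block.

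Let $\chi$ be the mean of $-\log(\text{ratio})$ for one block. Fix a small $\iota>0$, and let $\phi$ be the similarity given by the first $N=\lfloor(1-2\iota)t/\chi\rfloor$ blocks. Write its ratio as $e^{\ell-t}$. By large deviations, $\iota t\le\ell\le3\iota t$ outside an event of probability $O(e^{-c't})$, which we may ignore. In this range $\ell$ takes at most $(2+t)^{O(1)}$ values, because it depends only on how often each letter occurs.

Given $\phi$, we have $(s,s')=(\phi(\tilde s),\phi(\tilde s'))$, where $(\tilde s,\tilde s')$ is the analogous pair with $\ell$ in place of $t$. By (4.2), the conditional expectation of the product in (4.3) is $\Psi_\ell(k_\phi,g_\phi x)$, where
$$\Psi_\ell(k,y)=\mathbb E\big[F_1(ka_\ell u_{\tilde s}y)F_2(ka_\ell u_{\tilde s'}y)\big].$$
Let $\overline\Psi_\ell(k)=\int\Psi_\ell(k,y)\,dm(y)$. Then $\overline\Psi_\ell(k_\phi)$ is the conditional expectation of $\langle F_1,R_{u_{e^t(s'-s)}}F_2\rangle$. So it gives the main term in (4.3), and it remains to bound $\mathbb E\Psi^*_\ell(g_\phi x)$ for each fixed $\ell$, where
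$$\Psi_\ell^*(y)=\sup_k|\Psi_\ell(k,y)-\overline\Psi_\ell(k)|.$$

The function $\Psi_\ell(k,\cdot)$ is an average of functions $F(a_\ell u_{\tilde s}\,\cdot)$ with $\|F\|\lesssim1$, since $e^\ell(\tilde s'-\tilde s)$ is bounded. By (4.1), its variance with respect to $m$ is
$$\lesssim\iint(1+e^\ell|s_1-s_2|)^{-c'}\,d\mu(s_1)\,d\mu(s_2)\lesssim e^{-c'\ell}.$$
Also, $\Psi_\ell$ is $O(1)$-Lipschitz in $k$. Taking a net in $\mathrm{SO}(d)$ whose mesh is a small power of $e^{-\ell}$, we get $m(\Psi_\ell^*)\lesssim e^{-c'\ell}$. Since $\|\Psi^*_\ell\|\lesssim e^\ell$, Theorem 4.2 gives
$$\mathbb E\Psi_\ell^*(g_\phi x)\lesssim e^{-c'\iota t}+\operatorname{sys}(x)^{-d-1}e^{3\iota t-c'N},$$
with $c'$ independent of $\iota$. Choosing $\iota$ small and summing over $\ell$ proves (4.3).

Taking $F_2=1$ gives (A2) for $(s,x)$, and taking $F_2=F_1$ gives (A3). If $O\in\mathrm{SO}(d)$ and $k=\operatorname{diag}(O,1)$, then
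$$a_nu_{\lambda Os}x=ka_{n+\log\lambda}u_s\,(k^{-1}a_{-\log\lambda}x).$$
So (4.3) also gives admissibility of $(\lambda Os,x)$, with the filtration shifted by $\log\lambda$. If $\det O=-1$, apply this to a fixed reflection of $\mu$. ∎

Lebesgue measure on $[0,1]^d$ is self-similar. From now on we take $c$ small enough to serve for it as well as for the measure under study.

### 4.2. Comparison with Haar measure

Let $(s,x)$ be $(c,D)$-admissible, and let $\gamma$ be as in Lemma 3.5. Put
$$\eta=\frac c{100},\qquad\beta=\frac{\gamma\eta}2,\qquad\xi_j=e^{-\eta j},\qquad\rho_j=\xi_j^{12},\qquad n_j=j+\lceil\eta j\rceil,$$
and fix a $\rho_j$-kernel $\theta_j$ for each $j$. Since $\beta$ is independent of $\epsilon$, we may assume that $\alpha\le\beta$.

We first round the survival conditions so that they become measurable with respect to the filtration. Let $\tilde\psi_j=\psi(a_ju_{s_{n_j}}x)$. By (A1), there is $K_0>0$ with $|\tilde\psi_j-\psi(y_j)|\le K_0\xi_j$. Given $T$, define
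$$\chi_j^\pm=\mathbf 1\big[\tilde\psi_j+be^{j-T}>\mp2K_0\xi_j\big],\qquad W_j^\pm=\prod_{0\le i<j}\chi_i^\pm.$$
Then $W_j^\pm$ is $\mathcal F_{n_j}$-measurable, and $W_T^-\le f_T(y_0)\le W_T^+$. Moreover,
$$W_T^-=1\quad\Longrightarrow\quad\psi(y_j)\ge K_0\xi_j-be^{j-T}\ \text{ for all }j<T.\tag{4.4}$$

**Proposition 4.4.** *Let $W_j=W_j^\pm$ for a fixed choice of sign, let $\Phi\ge0$ be bounded and Lipschitz, and put*
$$Z_j=W_j\cdot\big(\theta_jf^\Phi_{T-j}\big)(y_j).$$
*Then for $0\le i\le T$,*
$$\mathbb E\big|\mathbb E\big(W_T\Phi(y_T)-Z_i\mid\mathcal F_i\big)\big|\lesssim De^{-\beta i}M_T\|\Phi\|.$$

*Proof.* Assume that $\|\Phi\|=1$. Since $f_0=1$, we have $|Z_T-W_T\Phi(y_T)|\lesssim\rho_T\le e^{-\beta T}M_T$. It remains to estimate $Z_{j+1}-Z_j$ for $i\le j<T$.

Let $\theta'(g)=\theta_{j+1}(a_1ga_{-1})$, which is a $\rho_j$-kernel. Then
$$Z_{j+1}=W_j\int\chi_j^\pm\,f^\Phi_{T-j-1}(a_1gy_j)\,\theta'(g)\,dg,$$
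while
$$W_j\cdot\big(\theta'f^\Phi_{T-j}\big)(y_j)=W_j\int\mathbf 1\big[\psi(gy_j)>-be^{j-T}\big]\,f^\Phi_{T-j-1}(a_1gy_j)\,\theta'(g)\,dg.$$
These two expressions agree unless $|\psi(y_j)+be^{j-T}|\lesssim\xi_j$. Apply (A2) to a majorant of this event with norm $O(\xi_j^{-1})$. By (3.1), the event has probability $\lesssim\xi_j+De^{-cj}\xi_j^{-1}\lesssim D\xi_j$. By Lemma 3.2(1), both expressions are $O(\rho_j^{-\alpha}M_{T-j})$. So with $H=(\theta'-\theta_j)f^\Phi_{T-j}$,
$$\mathbb E\big|Z_{j+1}-Z_j-W_jH(y_j)\big|\lesssim D\xi_j^\gamma M_{T-j}.$$

Next, $H(y_j)=(H\circ a_{-\ell})(y_{n_j})$ with $\ell=\lceil\eta j\rceil$. The weight $W_j$ is $\mathcal F_{n_j}$-measurable and at most $1$. So by (A3) and Lemma 3.5,
$$\mathbb E\big|\mathbb E(W_jH(y_j)\mid\mathcal F_i)\big|\le\mathbb E\big|\mathbb E(H(y_j)\mid\mathcal F_{n_j})\big|\lesssim\big(\xi_j^{2\gamma}+De^{-cj}\xi_j^{-28}\big)^{1/2}M_{T-j}\lesssim D\xi_j^\gamma M_{T-j}.$$
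Finally, $\xi_j^\gamma M_{T-j}\le e^{(\alpha-2\beta)j}M_T\le e^{-\beta j}M_T$. Summing over $j\ge i$ completes the proof. ∎

**Theorem 4.5.** *For sufficiently small $\epsilon$, the following hold for all $T\ge0$.*

1. *We have $M_T\le2P_T$. Consequently $P_{T-j}\le2e^{\alpha j}P_T$ and $P_{T+1}=(1-O(\epsilon^d))P_T$.*
2. *If $(s,x)$ is $(c,D)$-admissible with $D\lesssim\epsilon^{-d}$, then $\mathbb Ef_T(y_0)\le2P_T$.*
3. *If $(s,x_0)$ is $(c,D)$-admissible with $D\lesssim1$, then $\mathbb EW_T^\pm=(1+O(\epsilon^{c/3}))P_T$.*

*Proof.* Let $(s,x)$ be $(c,D)$-admissible with $D\lesssim\epsilon^{-d}$, so that $De^{-\beta j_0}\lesssim\epsilon^d$. Put $\Delta=\sum_{j<j_0}\mathbb P(\psi(y_j)\le3K_0)$. We claim that
$$P_T-O(j_0\epsilon^d+\Delta)M_T\ \le\ \mathbb EW_T^\pm\ \le\ P_T+O(j_0\epsilon^d)M_T.\tag{4.5}$$
Note that $\mathbb P(W_j^\pm=0)\le\Delta$ for $j\le j_0$. If $T<j_0$, then (4.5) follows from $1-P_T\lesssim j_0\epsilon^d$ and $M_T\ge1/e$.

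Suppose that $T\ge j_0$, and let $F=\theta_{j_0}f_{T-j_0}$. Since $\alpha j_0=1$, Lemma 3.2 gives
$$\sup F\lesssim M_T,\qquad\|F\|\lesssim\rho_{j_0}^{-1}M_T,\qquad m(F)=P_{T-j_0}=P_T+O(j_0\epsilon^dM_T).$$
By Proposition 4.4 with $i=j_0$ and $\Phi=1$,
$$\mathbb EW_T^\pm=\mathbb EF(y_{j_0})-\mathbb E\big[(1-W^\pm_{j_0})F(y_{j_0})\big]+O(\epsilon^dM_T).$$
By (A2), the first term is $m(F)+O(\epsilon^dM_T)$. The subtracted term lies between $0$ and $O(\Delta M_T)$. This proves (4.5).

(1) Let $s$ be uniform on $[0,1]^d$, and let $T\ge1$. If $f_T(u_sx)=1$ for some $s\in[0,1]^d$, then $\operatorname{sys}(x)\gtrsim r$, and Proposition 4.3 applies with $D\lesssim\epsilon^{-d}$. So (4.5) gives $M_T^0\le P_T+M_T/2$.

We now argue by induction, starting from $M_0=P_0=1$. We have $M_T=\max(M_T^0,e^{-\alpha}M_{T-1})$. If the maximum is $M_T^0$, then $M_T\le2P_T$ by the preceding inequality. Otherwise, Lemma 3.2(3) and the inductive hypothesis give
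$$P_T\ge(1-O(\epsilon^d))P_{T-1}\ge e^{-\alpha}P_{T-1}\ge\tfrac12e^{-\alpha}M_{T-1}=\tfrac12M_T.$$

(2) This follows from (1) and (4.5).

(3) We have $\operatorname{sys}(a_tu_sx_0)\gtrsim e^{-t}$ for $t\geq 0$, so $\psi(y_j)>3K_0$ when $j\le\frac13\log(1/\epsilon)$. For larger $j$, (3.1) and (A2) give $\mathbb P(\psi(y_j)\le3K_0)\lesssim\epsilon^d+e^{-cj}$. Hence $j_0\epsilon^d+\Delta\lesssim\epsilon^{c/3}$. Now apply (1) and (4.5). ∎

## 5. Hausdorff dimension of the set of survivors

In this section $b=1$. Define
$$\kappa=\kappa(\epsilon)=\liminf_{T\to\infty}\frac{-\log P_T}T.$$
This number makes no reference to $J$. By Theorem 4.5(1), $0\le\kappa\le\alpha$.

**Proposition 5.1.** *Let $(s,x_0)$ be $(c,D)$-admissible with $D\lesssim1$. Suppose that the law $\mu$ of $s$ is Ahlfors $\delta$-regular, with compact support $J$.*

1. *The upper box dimension of $\mathrm{BA}_d(\epsilon)\cap J$ is at most $\delta-\kappa$.*
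2. *Suppose that there are $\kappa_1$, $K$, $j_1$ and a summable sequence $(e_j)$ such that, for infinitely many $T$ and all $j_1\le j<T$,*
$$P_T^{-1}\,\mathbb E(W_T^-\mid\mathcal F_j)\le Ke^{\kappa_1j}+U_{j,T},\qquad U_{j,T}\ge0,\qquad\mathbb EU_{j,T}\le e_j.\tag{5.1}$$
*Then $\dim_H(\mathrm{BA}_d(\epsilon)\cap J)\ge\delta-\kappa_1$.*

*Proof.* (1) By (3.3), we have $f_T(u_sx_0)=1$ throughout the $c_1e^{-T}$-neighborhood of $\mathrm{BA}_d(\epsilon)$. By Theorem 4.5(2), this neighborhood has $\mu$-measure at most $2P_T$. By Ahlfors regularity, $\mathrm{BA}_d(\epsilon)\cap J$ can therefore be covered by $O(e^{\delta T}P_T)$ balls of radius $e^{-T}$.

(2) Let $\mathcal B_j\in\mathcal F_j$ be the event that the left side of (5.1) exceeds $2Ke^{\kappa_1j}$. On this event it is at most $2U_{j,T}$, so $P_T^{-1}\mathbb E[W_T^-\mathbf 1_{\mathcal B_j}]\le2e_j$. Increase $j_1$ so that $\sum_{j\ge j_1}2e_j\le1/4$. Define a measure on $J$ by
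$$\tau_T(A)=P_T^{-1}\,\mathbb E\Big[W_T^-\,\mathbf 1[s\in A]\prod_{j_1\le j<T}(1-\mathbf 1_{\mathcal B_j})\Big].$$
By Theorem 4.5(3), its total mass lies in $[1/4,2]$.

Let $B$ be a ball of radius $e^{-j}$, where $j_1\le j<T$. By (A1) and Ahlfors regularity, the event $\{s\in B\}$ is contained in an $\mathcal F_j$-measurable event of probability $O(e^{-\delta j})$. Hence $\tau_T(B)\lesssim Ke^{-(\delta-\kappa_1)j}$.

Let $\tau$ be a weak limit of these measures as $T\to\infty$. It is nonzero and satisfies the same bound on open balls. By (4.4), every $s$ in its support has $\psi(a_ju_sx_0)\ge K_0\xi_j>0$ for all $j$, and so lies in $\mathrm{BA}_d(\epsilon)$. The mass distribution principle completes the proof. ∎

We will verify (5.1) along the following sequences of times. For $\kappa'>\kappa$, the sequence $e^{\kappa'T}P_T$ is unbounded, so it attains a new maximum infinitely often. At each such *record time* $T$,
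$$P_{T-j}\le e^{\kappa'j}P_T\qquad(0\le j\le T).\tag{5.2}$$

## 6. Applications to fractals and curves

### 6.1. Proof of Theorem 2.1

Take $b=1$. Let $\mu$ be the natural self-similar measure on $J$. It is Ahlfors $\delta$-regular by the open set condition. Let $s$ and $(\mathcal F_n)$ be as in the proof of Proposition 4.3, with $x=x_0$.

Fix $\kappa'>\kappa$, a record time $T$, and $j<T$. Conditionally on $\mathcal F_j$, we have $y_j=u_{\lambda O\tilde s}x'$. Here $\tilde s$ has law $\mu$, while $\lambda$, $O$ and $x'$ are fixed, and $\lambda$ lies between the smallest contraction ratio and $1$. If $f_{T-j}(y_j)=1$ with positive conditional probability, then $\operatorname{sys}(x')\gtrsim r$. So Proposition 4.3, Theorem 4.5(2) and (5.2) give
$$\mathbb E(W_T^-\mid\mathcal F_j)\le\mathbb E\big(f_{T-j}(y_j)\mid\mathcal F_j\big)\le2P_{T-j}\le2e^{\kappa'j}P_T.$$
This is (5.1) with $\kappa_1=\kappa'$ and $U_{j,T}=0$.

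Let $\kappa'\downarrow\kappa$. By Proposition 5.1, the Hausdorff and box dimensions of $\mathrm{BA}_d(\epsilon)\cap J$ both equal $\delta-\kappa$. The case $J=[0,1]^d$, together with periodicity, gives
$$\dim_H\mathrm{BA}_d(\epsilon)=d-\kappa.\tag{6.1}$$
Formula (2.1) follows. ∎

### 6.2. Proof of Theorem 2.3

Take $b=1$. We work with a $C^2$ embedding $\varphi:[0,1]^\delta\to\mathbb R^d$, with image $J$, such that for some $c>0$:

- **(M1)** $\operatorname{Leb}\{\omega:|D\varphi(\omega)^{\mathsf T}e|\le\zeta\}\lesssim\zeta^c$ for all unit vectors $e$ and all $\zeta>0$;
- **(M2)** $\int_IF(a_tu_{\varphi(\omega)}x_0)\,d\omega=|I|\,m(F)+O(e^{-ct}\|F\|)$ for all boxes $I\subset[0,1]^\delta$ and all $t\ge0$.

For a planar arc with nonvanishing curvature, parametrized at constant speed, (M1) holds with $c=1$. Condition (M2) is due to Yang [22, Corollary 1.6 and its proof]. The corollary is stated for the whole arc. Its proof divides the arc into exponentially short pieces and shows that all but an exponentially small proportion of them equidistribute individually. This gives (M2) uniformly in $I$. One passes from $C_c^\infty$ to bounded Lipschitz test functions by convolution and a cutoff in the cusp.

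Let $\omega$ be uniform on $[0,1]^\delta$, and let $s=\varphi(\omega)$ and $x=x_0$. By subdividing into small cubes and decreasing $c$, we deduce from (M2) that
$$\mathbb E\Phi(y_n,\omega)=\iint\Phi\,dm\,d\omega+O(e^{-cn}\|\Phi\|)\tag{6.2}$$
for bounded Lipschitz functions $\Phi$ on $X\times[0,1]^\delta$.

Let $h$ be uniform on $[0,1)^\delta$ and independent of $\omega$. Choose a nonincreasing sequence of powers of $1/2$, denoted $\sigma_n$ and comparable to $e^{-n}$, such that $\varphi$ maps cubes of side $\sigma_n$ to sets of diameter at most $c_1e^{-n}$. Let $\mathcal F_n$ be generated by $h$ and the cube of the grid $h+\sigma_n\mathbb Z^\delta$ that contains $\omega$.

**Lemma 6.1.** *After decreasing $c$, the pair $(s,x_0)$ is $(c,D)$-admissible with $D\lesssim1$.*

*Proof.* Only (A3) needs proof. Put $\Lambda_\omega=e^n\sigma_nD\varphi(\omega)$. The relative position $z\in[0,1)^\delta$ of $\omega$ in its cube is uniform and independent of $\omega$. Unless $\omega$ is within $\sigma_n$ of the boundary, Taylor's formula gives
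$$\mathbb E(F(y_n)\mid\mathcal F_n)=\int_{[0,1]^\delta}F(u_{\Lambda_\omega(z'-z)}y_n)\,dz'+O(e^{-n}\|F\|).$$
Define
$$F^\sharp(y,\omega)=\bigg(\int\Big|\int F(u_{\Lambda_\omega(z'-z)}y)\,dz'\Big|^2dz\bigg)^{1/2}.$$
Then $\|F^\sharp\|\lesssim\|F\|$. For $p=1,2$ and any weight $0\le W\le1$ that depends only on $\omega$, integrating first in $z$ gives
$$\mathbb E\big[W\,|\mathbb E(F(y_n)\mid\mathcal F_n)|^p\big]\le\mathbb E\big[W\,F^\sharp(y_n,\omega)^p\big]+O(e^{-n}\|F\|^p).\tag{6.3}$$
Let $\nu_n$ be the law of $\Lambda_\omega(z'-z)$ for independent uniform $\omega,z,z'$. By invariance of $m$,
$$\iint(F^\sharp)^2\,dm\,d\omega=\langle F,A_{\nu_n}F\rangle.\tag{6.4}$$
If $|D\varphi(\omega)^{\mathsf T}e|>\zeta^{1/2}$, then $e\cdot\Lambda_\omega(z'-z)$ has conditional density $O(\zeta^{-1/2})$ given $\omega$. So by (M1), the measures $\nu_n$ are uniformly decaying. Now (A3) follows from (6.2), (6.3) and (6.4). ∎

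A short piece of a curve is almost straight, so we cannot restart the argument on each piece as we did in §6.1. Instead we show that the surviving orbits remain well distributed.

**Lemma 6.2.** *There is a constant $A$, independent of $\epsilon$, such that for all bounded Lipschitz $\Phi\ge0$ on $X\times[0,1]^\delta$ and all $1\le L\le cj$,*
$$\mathbb E\big[f_j(y_0)\Phi(y_j,\omega)\big]\lesssim_\epsilon e^{A\alpha L}P_j\Big(\iint\Phi\,dm\,d\omega+e^{-L}\|\Phi\|\Big).$$

*Proof.* Let $i=\lceil(\delta+1)L/\beta\rceil$. If $j\le2i$, then $P_j\gtrsim e^{-2\alpha i}$, and the claim follows from (6.2). So suppose that $S=j-2i\ge1$.

Divide $[0,1]^\delta$ into cubes $I$ of side comparable to $e^{-L}$, and put $\Phi_I(y)=\max_{\omega\in I}\Phi(y,\omega)$. Then $\|\Phi_I\|\le\|\Phi\|$ and
$$\sum_I|I|\,m(\Phi_I)\lesssim\iint\Phi\,dm\,d\omega+e^{-L}\|\Phi\|.$$
Consider the event that the level-$i$ cube containing $\omega$ meets $I$. It is $\mathcal F_i$-measurable, it contains $\{\omega\in I\}$, and it is contained in $\{\omega\in I'\}$ for a box $I'$ with $|I'|\lesssim|I|$. Apply Proposition 4.4 with $T=j$ and the sign $+$. Then apply (M2) on $I'$, using Lemma 3.2(1) to bound the error. This gives
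$$\mathbb E\big[\mathbf 1_I(\omega)f_j(y_0)\Phi_I(y_j)\big]\lesssim|I|\,m\big(f_{j-i}^{\Phi_I}\big)+e^{-\beta i}P_j\|\Phi\|.\tag{6.5}$$

By (3.3), there is a constant $c_2\in(0,1)$ such that $f_{j-i}(u_{c_2e^{-S}w}y)\le f_S(y)$ for all $w\in[0,1]^d$. So by invariance of $m$,
$$m\big(f_{j-i}^{\Phi_I}\big)\le\int f_S(y)\int_{[0,1]^d}\Phi_I(a_iu_{c_2w}a_Sy)\,dw\,dm(y).$$
When $f_S(y)=1$ we have $\operatorname{sys}(a_Sy)\gtrsim r$. Proposition 4.3, for Lebesgue measure with $\lambda=c_2$, then bounds the inner integral, and we get
$$m\big(f_{j-i}^{\Phi_I}\big)\lesssim_\epsilon P_S\big(m(\Phi_I)+e^{-ci}\|\Phi\|\big).$$
Finally, $P_S\le2e^{2\alpha i}P_j$ and $e^{\delta L-\beta i}\le e^{-L}$. Summing (6.5) over the $O(e^{\delta L})$ cubes proves the lemma. ∎

We can now verify (5.1). Fix $0<\iota<1$, put $\kappa'=\kappa+\beta\iota/4$, and let $T$ be a record time. Let $j<T$ be large in terms of $\iota$ and $\epsilon$.

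If $\mathbb E(W_T^-\mid\mathcal F_j)>0$, then the level-$j$ cube contains a point $\omega'$ with $f_T(u_{\varphi(\omega')}x_0)=1$. In that case $f_j(y_0)=1$, by (3.3). So Proposition 4.4, with $i=j$ and $\Phi=1$, gives
$$\mathbb E(W_T^-\mid\mathcal F_j)\le f_j(y_0)\,\mathbb E\big(\theta_jf_{T-j}(y_j)\mid\mathcal F_j\big)+U,\qquad U\ge0,\quad\mathbb EU\lesssim e^{-\beta j}P_T.\tag{6.6}$$
Let $i_0=\lceil\iota j\rceil$, and write
$$\theta_jf_{T-j}=\theta_{i_0}f_{T-j}+\sum_{i_0\le i<j}H_i,\qquad H_i=(\theta_{i+1}-\theta_i)f_{T-j}.$$
By Lemma 3.2(1) and Theorem 4.5(1), the first term is $O(e^{\iota j}P_{T-j})$ everywhere.

For the other terms, form $H_i^\sharp$ with $n=j$. By Lemma 3.5 and (6.4),
$$\iint H_i^\sharp\,dm\,d\omega\lesssim\xi_i^\gamma P_{T-j},\qquad\|H_i^\sharp\|\lesssim\|H_i\|\lesssim\xi_i^{-14}P_{T-j}.$$
Apply (6.3) with $p=1$, and then Lemma 6.2 with $L=15\eta i$. We may assume that $15A\alpha\le\gamma/2$; this condition on $\epsilon$ does not involve $\iota$. We obtain
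$$\mathbb E\big[f_j(y_0)\,|\mathbb E(H_i(y_j)\mid\mathcal F_j)|\big]\lesssim_\epsilon\big(\xi_i^{\gamma/2}P_j+e^{-j}\xi_i^{-14}\big)P_{T-j}\lesssim e^{-\beta i}P_jP_{T-j}.$$

Sum over $i$, insert the result into (6.6), and use (5.2). This gives (5.1) with $\kappa_1=\kappa'+\iota$ and
$$\mathbb EU_{j,T}\lesssim_\epsilon e^{-\beta j}+e^{(\kappa'-\beta\iota)j}P_j.$$
By the definition of $\kappa$, we have $P_j\le e^{-(\kappa-\beta\iota/4)j}$ for large $j$. So the right side is $O(e^{-\beta\iota j/2})$, which is summable.

Let $\iota\downarrow0$. By Proposition 5.1, the Hausdorff and box dimensions of $\mathrm{BA}_d(\epsilon)\cap J$ both equal $\delta-\kappa$. Together with (6.1), this proves (2.1) for $J$, and in particular Theorem 2.3. ∎

### 6.3. Proof of Theorem 2.4

Take $b=0$. Given $Q\ge1$, choose $T\ge0$ with $re^{dT/(d+1)}\le Q<re^{d(T+1)/(d+1)}$. Let $s$ have law $\mu$. The pair $(s,x_0)$ is admissible by Proposition 4.3 or Lemma 6.1. By (3.2),
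$$\mathbb Ef_{T+1}(y_0)\le\mu\big(\mathrm{BA}_d(\epsilon,Q)\big)\le\mathbb Ef_T(y_0).$$
By parts (1) and (3) of Theorem 4.5, both bounds equal $(1+O(\epsilon^{c/3}))P_T$. The same is true for Lebesgue measure on $[0,1]^d$, and the theorem follows. ∎
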